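\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jc}{\langle t-r\rangle}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gd}{\bar\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title{Global Existence for the 2D Incompressible Elastodynamics
in Exterior Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
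\maketitle

\begin{abstract}
We study incompressible Hookean elastodynamics in the plane outside a rigid
obstacle, with the Dirichlet boundary condition. For every obstacle that admits
a Morawetz vector field, in particular every smooth star-shaped obstacle, we
prove that small compatible data and forces generate global smooth solutions.
The highest-order generalized energy stays bounded, and the solution scatters
to a free shear wave. The known global results, due to Lei \cite{Lei}, Wang
\cite{Wang} and Cai \cite{Cai}, concern the whole plane. A boundary creates a
nonlocal pressure which is linear in the solution. We control it by a local
energy estimate for the hyperbolic Stokes system with no loss of derivatives.
The nonlinear analysis rests on Cai's combination of the div-curl
decomposition with Alinhac's ghost weight.
\end{abstract}

\quad 2020 Mathematics Subject Classification: 35L72, 35Q74, 74B20.

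\section{Introduction}
A small elastic wave remains smooth when dispersion is stronger than nonlinear
steepening. In two dimensions the balance is delicate, since free waves decay
only like $t^{-1/2}$. Dispersion is known to prevail in an incompressible
Hookean body that fills the plane. Here we ask whether it still does when the
body is bonded to a fixed rigid inclusion, which reflects the waves.

Let $K\subset\R^2$ be the closure of a smooth, bounded, simply connected
domain, and let $D=\R^2\setminus K$. Under a body force $f$, the flow map
$X(t,y)=y+Y(t,y)$ and the pressure $p$ make the action
\[
\int\!\!\int_D\Big(\frac12|\partial_tX|^2-\frac12|\nabla X|^2
+p\,(\det\nabla X-1)+f\cdot X\Big)\,dy\,dt
\]
stationary. With $F=I+\nabla Y$ and $\Box=\partial_t^2-\Delta$, the problem is
\begin{equation}\label{E}
\begin{cases}
\Box Y+F^{-\top}\nabla p=f,\qquad \det F=1\quad\text{in }D,\\
Y|_{\partial D}=0,\qquad (Y,\partial_tY)|_{t=0}=(Y_0,Y_1).
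\end{cases}
\end{equation}

In the whole plane the pressure of the unforced system is quadratic, has a null
structure, and is one derivative smoother than a direct count suggests. All
three properties fail for \eqref{E}. The pressure now has a harmonic part,
driven linearly by the shear on $\partial D$, which spreads with infinite
speed. The obstacle also destroys the translation, rotation and scaling
symmetries. We show that small solutions are nevertheless global, with no
growth of the highest-order energy.

\subsection{A review of related results}
In $\R^3$, small solutions of compressible elastodynamics are global under a
null condition, by Sideris \cite{Sid} and Agemi \cite{Age}. For incompressible
materials see Ebin \cite{Ebin} and Sideris--Thomases \cite{ST}. In $\R^2$,
Alinhac \cite{Ali} introduced the ghost weight to treat scalar quasilinear
equations with null conditions. Lei, Sideris and Zhou \cite{LSZ} used it to
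obtain almost global incompressible elastic waves. Global existence was proved
by Lei \cite{Lei}, who found the strong null structure of the Hookean system,
and afterwards by Wang \cite{Wang}. Cai \cite{Cai} removed the growth of the
highest-order energy from Lei's theorem.

Outside three dimensional obstacles, global existence under the null condition
is known for quasilinear wave equations \cite{KSS,MS05} and for compressible
elastic waves \cite{MT}. The two dimensional Dirichlet problem for a scalar
quadratic quasilinear equation was settled only recently, by Hou, Yin and Yuan
\cite{HYY1,HYY2}. All these equations are local, have finite propagation speed,
and come with a classical theory of local energy decay.

Much less is known for incompressible elastodynamics with the Dirichlet
condition. Hrusa and Renardy \cite{HR} proved local existence in bounded
domains. The linearization, called the hyperbolic Stokes system, has been
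studied in bounded domains in control theory, see \cite{CS}. With viscosity,
small global solutions were constructed by Lin and Zhang \cite{LZ}. We know of
no earlier global or almost global result for the inviscid system outside an
obstacle.

\subsection{Notations and main theorem}
We write $r=|y|$, $\omega=y/r$, $\langle a\rangle=(1+a^2)^{1/2}$,
$(\nabla Y)_{ij}=\partial_jY^i$ and
\[
\partial=(\partial_t,\nabla),\qquad \nabla^\perp=(-\partial_2,\partial_1),
\qquad \gd=\omega\partial_t+\nabla .
\]
The $L^2$ norm in space is $\|\cdot\|$, and $H^\infty=\bigcap_kH^k(D)$. A
superscript $\le k$ indicates a sum over all derivatives of order at most $k$.
Let $B_R=\{r<R\}$, $D_R=D\cap B_R$, and let $\nu$ be the unit normal of
$\partial D$ pointing into $D$.

We assume that, for some choice of origin, there is a smooth vector field $m_0$
on $\overline D$ with
\begin{equation}\label{M}
m_0\cdot\nu>0\ \text{ on }\partial D,\qquad
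\nabla m_0+(\nabla m_0)^\top\ge0,\qquad m_0=y\ \text{ for large }r.
\end{equation}
If $K$ is star-shaped, that is $y\cdot\nu\ge0$, we obtain $m_0$ by adding to
$y$ a small multiple of a compactly supported extension of $\nu$. Multipliers
of this type go back to Morawetz. In the plane they reach far beyond
star-shaped obstacles, see \cite[\S4]{MRS} and the discussion in
\cite[\S1.1]{CSGS}. After rescaling, $K\subset B_{1/2}$.

Fix smooth radial functions $\zeta,\chi$ with values in $[0,1]$ such that
\[
\zeta=0\ \ (r\le1),\quad \zeta=1\ \ (r\ge2),\qquad
\chi=1\ \ (r\le3),\quad \chi=0\ \ (r\ge4).
\]
Let $\Gamma$ denote one of the vector fields
\[
\partial_t,\quad \zeta\partial_1,\quad\zeta\partial_2,\quad
\zeta\partial_\theta,\quad S=t\partial_t+\zeta r\partial_r .
\]
They act componentwise and preserve the Dirichlet condition. For a word $\alpha$
in these five letters, $\Gamma^\alpha$ is the corresponding product and
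$|\alpha|$ is its length. The generalized energy is
\[
\mathcal E_N(t)=\sum_{|a|+|\alpha|\le N}\|\partial\nabla^a\Gamma^\alpha Y(t)\|^2 .
\]

We call $(Y_0,Y_1,f)$ \emph{compatible} if \eqref{E} has a formal power series
solution $\sum_j(Y_j,p_j)t^j/j!$ with $Y_j,\nabla p_j\in H^\infty$ and
$Y_j|_{\partial D}=0$. This is necessary for a smooth solution to exist, and
the coefficients $Y_j,\nabla p_j$ are determined by the data (see Lemma
\ref{local}). Compatible data are \emph{admissible} if
$\jr^{|a|}\nabla^aY_j\in H^\infty$ for all $a,j$.

\begin{thm}\label{main}
Assume \eqref{M}, and let $N\ge7$, $R_0>0$. There exist $\epsilon_0,C_0>0$,
depending only on $K,N,R_0$, with the following property. Let
$f\in C^\infty([0,\infty)\times\overline D)$ be supported in $\{t+r\le R_0\}$,
let $(Y_0,Y_1,f)$ be admissible, and suppose that
\begin{equation}\label{small}
\sum_{j+|a|\le N+1}\|\jr^{|a|}\nabla^aY_j\|_{L^2\cap L^{4/3}}+\|f\|_{C^N}
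\le\epsilon\le\epsilon_0 .
\end{equation}
Then \eqref{E} has a unique solution
$(Y,\nabla p)\in C^\infty([0,\infty);H^\infty)$, and
\[
\mathcal E_N^{1/2}(t)\le C_0\epsilon\qquad\text{for all }t\ge0 .
\]
Moreover, there is a finite energy solution of $\Box Y^+=0$, $\dv Y^+=0$ on
$\R^{1+2}$ such that $\|\partial(Y-Y^+)(t)\|_{L^2(D)}\to0$ as $t\to\infty$.
\end{thm}

\begin{remark}
The compatibility conditions are nonlocal, so we give examples. A body at rest
is admissible with any $f$ as above that vanishes near $t=0$. For $f=0$, let
$X$ rotate each circle $|y-y_0|=\rho$ by an angle $\vartheta(t,\rho)$, where
$\vartheta$ is a smooth radial free wave in four space dimensions. This solves
the equations in $\R^2$. Its data are admissible when they are supported in a
disc about $y_0$ disjoint from $K$.
\end{remark}

\begin{remark}
No symmetry is assumed. We do not treat trapping obstacles, or strain energies
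other than the Hookean one.
\end{remark}

The proof is a bootstrap in space-time norms on $[0,T]$. Write
$L^pL^q=L^p([0,T];L^q)$ and $\|h\|_{L^{2,\sigma}}=\|\jr^\sigma h\|$. Throughout,
\[
s=\tfrac58 .
\]
Solutions are measured by
\[
\|u\|_{\cX}=\|\partial u\|_{L^\infty L^2}+\|u\|_{L^\infty L^4}
+\|\partial u\|_{L^2L^{2,-s}}+\|u\|_{L^2L^{2,s-2}}
+\|\jc^{-1}\gd u\|_{L^{5/2}L^2}.
\]
Sources and D'Alembertians are measured in the sum spaces
\[
\cN=L^1(L^2\cap L^{4/3})+L^2L^{2,2-s},\quad
\cP_0=L^1L^2+L^2L^{2,s},\quad \cP=\cP_0+L^{5/4}L^2 .
\]
We have $\cN\subset\cP_0\subset\cP$. The three norms are equivalent for
functions supported in a fixed ball, since $L^{5/4}\subset L^1+L^2$. We write
$O_{\cN}(a)$ for a function with $\cN$ norm $\lesssim a$. Finally, put
$\cH_R=(L^2\cap L^\infty)([0,T];L^2(D_R))$. Then
$\|\partial^{\le1}u\|_{\cH_R}\lesssim_R\|u\|_{\cX}$, and the reverse inequality
holds if $u$ vanishes for $r\ge R$. From Section \ref{slin} on, no constant
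depends on $T$.

\subsection{Key ideas}
The starting point is taken from Cai \cite{Cai}. By incompressibility, the
gradient part of $\Gamma^\alpha Y$ is quadratic, and so it decays in $L^2$. The
divergence-free part solves an equation with cubic source, and it suffices to
apply the ghost weight to this part. Together these facts make the source
integrable in time, even at the highest order. As in Lei \cite{Lei}, a
derivative is saved by writing the Jacobian as a divergence in either of its
two factors.

Near the boundary this scheme loses derivatives, because
$\Box\Gamma^\alpha Y$ is no longer controlled there by the energy. We therefore
correct the divergence in two ways. For $r\le3$ we use a local correction,
whose leading part is the Piola transform $F^{-1}\Gamma^\alpha Y$. For $r\ge4$
we use the gradient correction of the div-curl decomposition. The result $u$ is
divergence free, vanishes on $\partial D$, and solves
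\[
G\Box u+\nabla q\in\cN,\qquad G=I+\chi(F^\top F-I).
\]
Thus the problem is symmetric and quasilinear near the obstacle, and semilinear
away from it.

For this system we prove a local energy estimate without loss. Up to a term of
order zero, a Morawetz multiplier is a Lie derivative, which is orthogonal to
gradients. The remaining pressure term is controlled by the boundary term that
the multiplier itself produces. At bounded frequencies we prove a limiting
absorption principle, uniform down to frequency zero. This step needs sources
in $L^1L^{4/3}$, and the decay gained by Cai's method is enough to provide it.
The commutators caused by the cutoff $\zeta$ are removed by induction on the
number of letters other than $\partial_t$, in the spirit of Metcalfe and Sogge
\cite{MS05,MS06}.

Section \ref{spre} contains identities, standard inequalities and the local
theory. The linear estimate is proved in Section \ref{slin}. Section \ref{sdec}
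treats decay and the null form, and Section \ref{sen} closes the energy
estimate.

\section{Preliminaries}\label{spre}
We first record the algebra of the constraint. For vector fields $U,V$ set
\[
B(U,V)=(\cof\nabla V)^\top U,\qquad
\{U,V\}=\dv B(U,V)=\nabla^\perp U^1\cdot\nabla V^2+\nabla^\perp V^1\cdot\nabla U^2 .
\]
The bracket is symmetric, and $B$ does not differentiate its first argument.
The condition $\det F=1$ gives
\begin{equation}\label{con}
\dv Y+\tfrac12\{Y,Y\}=0,\qquad B(U,Y)=(F^{-1}-I)U .
\end{equation}
For $Z=z^0(t)\partial_t+z(y)\cdot\nabla$ let
$\cL_Zu=Zu-(u\cdot\nabla)z+(\dv z)u$. Direct differentiation shows that
\begin{equation}\label{Lie}
\dv\cL_Zu=(Z+\dv z)\dv u,\qquad (Z+\dv z)\{U,V\}=\{ZU,V\}+\{U,ZV\}.
\end{equation}

Let $\cV$ be the space of divergence-free fields in $L^2(D)$ with zero normal
trace. Its orthogonal complement consists of the gradients in $L^2(D)$. Let
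$\mathbb P_D$ be the projection onto $\cV$. The Stokes operator
$\mathcal A=-\mathbb P_D\Delta$, with domain $\cV\cap H^1_0\cap H^2$, is
self-adjoint and nonnegative. On $\R^2$ we put $\cR=\nabla\Delta^{-1}\dv$ and
$\mathbb P=I-\cR$.

The next lemma collects three known estimates.

\begin{lem}\label{std}
{\rm(i)} $\cR$ is bounded on $L^q(\R^2)$ for $1<q<\infty$, and on
$L^{2,\sigma}(\R^2)$ for $|\sigma|<1$.

{\rm(ii)} For $r\ge2$, \
$r|h(y)|^2\lesssim\sum_{a,b\le1}\|\partial_r^a\partial_\theta^bh\|^2_{L^2(r\ge2)}$.

{\rm(iii)} If $v|_{\partial D}=0$, $k\ge0$ and $R\ge1$, then
\begin{align*}
\|v\|_{H^{k+2}(D_R)}+\|\nabla\pi\|_{H^k(D_R)}\lesssim_{k,R}{}&
\|\Delta v-\nabla\pi\|_{H^k(D_{R+1})}\\
&+\|\dv v\|_{H^{k+1}(D_{R+1})}+\|v\|_{L^2(D_{R+1})}.
\end{align*}
\end{lem}

Part (i) holds because $\jr^{2\sigma}$ is an $A_2$ weight \cite[Ch.~V]{Stein}.
For (ii) see the proof of \cite[Lemma 3.1]{Lei}. Part (iii) is elliptic
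regularity \cite{ADN}. No norm of $\pi$ is needed on its right side. Indeed,
after subtracting a solution of the Dirichlet Stokes problem in $D_{R+1}$, one
is left in $D_{R+1/2}$ with $\nabla^\perp\psi$, where $\psi$ is biharmonic and
$\psi=\partial_\nu\psi=0$ on $\partial D$.

We need local solutions in an unbounded domain and with weights, so we include
a proof. The method, energy estimates for time derivatives followed by elliptic
estimates, is that of \cite{DH,HR}.

\begin{lem}\label{local}
There is $\delta_0>0$ such that compatible data with $|\nabla Y_0|\le\delta_0$
and $f\in C_c^\infty([0,\infty)\times\overline D)$ generate, for some $T>0$, a
unique solution $(Y,\nabla p)\in C^\infty([0,T];H^\infty)$. A solution on a
bounded interval $[0,T)$ extends beyond $T$ if $|\nabla Y|\le\delta_0$ and
$\|\partial^{\le7}Y\|$ is bounded. For admissible data, all $\Gamma^\alpha Y$
and $\nabla\Gamma^\alpha p$ are smooth in $t$ with values in $H^\infty$.
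\end{lem}

\begin{proof}
\emph{Step 1: the iteration.} We iterate on $(V,\pi)=(\partial_tY,\partial_tp)$.
Let $(\bar V,\nabla\bar\pi)\in C^\infty([0,T];H^\infty)$ have the Taylor series
at $t=0$ given by the formal solution, with $\bar V|_{\partial D}=0$. Borel's
lemma provides a first such pair. Put
\[
\bar Y=Y_0+\int_0^t\bar V,\qquad \bar p=p_0+\int_0^t\bar\pi,\qquad
\bar A=\cof(I+\nabla\bar Y),
\]
and suppose that $T\le1$ and $|\nabla\bar Y|\le2\delta_0$. The next iterate has
the same Taylor series and solves
\begin{equation}\label{it}
\Box V+\bar A\nabla\pi=\partial_tf-\partial_t\bar A\,\nabla\bar p,\qquad
\dv(\bar A^\top V)=0,\qquad V|_{\partial D}=0 .
\end{equation}
Here $\dv(\bar A^\top V)=\bar A:\nabla V=\dv V+\{V,\bar Y\}$.

Ellipticity and the complementing condition of \cite{ADN} are stable under
perturbation. We fix $\delta_0$ so that they hold for the spatial part of
\eqref{it}. Freezing coefficients and summing the local estimates, we get for
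$v|_{\partial D}=0$
\begin{equation}\label{ell}
\|v\|_{H^{k+2}}+\|\nabla\pi\|_{H^k}\lesssim
\sum_{|a|\le k}\|\Delta\nabla^av-\bar A\nabla\nabla^a\pi\|
+\sum_{|a|\le k+1}\|\bar A:\nabla\nabla^av\|+\|v\|_{H^1},
\end{equation}
with a constant depending on $k$ and $\|\bar A\|_{C^1}$.

To solve \eqref{it}, use the unknown $u=\bar A^\top V\in\cV\cap H^1_0$. With
$\bar G=(\bar A^\top\bar A)^{-1}$, the equation says that
$\bar G\Box u+\nabla\pi$ equals a given source plus terms linear in
$\partial^{\le1}u$. After subtracting Borel sums for $u$ and $\nabla\pi$, the
data vanish and the source is flat at $t=0$. Apply Galerkin's method in
$\cV\cap H^1_0$. Differentiate the Galerkin equations $j$ times in $t$, test
with $\partial_t^{j+1}u$, and integrate by parts in $t$ in the commutators that
contain $\nabla\partial_t^{j+1}u$. This bounds every time derivative in
$H^1_0$. Elliptic regularity then gives
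$(V,\nabla\pi)\in C^\infty([0,T];H^\infty)$.

\emph{Step 2: bounds.} Let
$e_n=\|\partial^{\le n+1}V\|+\|\partial^{\le n-1}\nabla\pi\|$, and define
$\bar e_n$ likewise. We claim that
\begin{equation}\label{en}
e_n(t)\le C_n\Big(1+\int_0^t(e_n+\bar e_n)\Big),\qquad n\ge6,
\end{equation}
where $C_n$ depends on the data and on $\sup_{[0,t]}(e_{n-1}+\bar e_{n-1})$.

Give $V,\bar V,\bar A$ order $0$, $\nabla\bar p$ order $1$ and $\nabla\pi$
order $2$, and let each derivative add one. Below, purely spatial derivatives
of $\bar A$ and $\nabla\bar p$ occur with order at most $n$. They are bounded
in $L^2$ by the right side of \eqref{en}. Every other factor is bounded in
$L^2$ by $C_n$ if its order is at most $n$, and by $e_n+\bar e_n$ if its order
is $n+1$. Since $n\ge6$, the factor of lower order in each product below is
bounded in $L^\infty$ by $C_n$.

Apply $\partial_t^n$ to \eqref{it}. The constraint becomes
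$\dv(\bar A^\top\partial_t^nV+b)=0$. Here $b$ is obtained by writing each
bracket $\{\partial_t^{n-i}V,\partial_t^{i-1}\bar V\}$, $1\le i\le n$, as
$\dv B$ with the factor of higher order first. So
$u=\bar A^\top\partial_t^nV+b$ lies in $\cV\cap H^1_0$, and
$\|\partial^{\le1}b\|\le C_n$. Up to bounded matrices,
$\bar G\Box u+\nabla\partial_t^n\pi$ consists of $\partial_t^{n+1}f$ and of
products of total order at most $n+2$ whose factors have order at most $n+1$.
Testing with $\partial_tu$ bounds $\|\partial^{\le1}\partial_t^nV\|$ by the
right side of \eqref{en}.

Next apply \eqref{ell} to $\partial_t^j(V,\pi)$ with $k=n-1-j$, for
$j=n-1,\dots,0$ in turn. The right side contains
$\|\partial_t^{j+2}V\|_{H^k}$, which is already estimated, and products of
total order at most $n+1$ whose factors have order at most $n$. This proves
\eqref{en}.

\emph{Step 3: convergence.} We have
$e_{n-1}(t)\lesssim e_{n-1}(0)+\int_0^te_n$. So for small $T$, \eqref{en} with
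$n=6$ and a continuity argument bound $e_6$ along the iteration and preserve
$|\nabla\bar Y|\le2\delta_0$. Induction on $n$ and Gronwall's inequality bound
every $e_n$ on the same interval.

The difference of two successive iterates is flat at $t=0$. It solves
\eqref{it} with right sides that are linear in the preceding difference and
have the same structure. Step 2 gives $d_6\le C\int_0^t(d_6+\bar d_6)$ for the
corresponding norms of these differences. Hence the iterates converge, by
interpolation in all norms. The limit solves the time derivative of \eqref{E},
with $\cof F$ in place of $F^{-\top}$. By compatibility it solves \eqref{E}.

The same difference estimate gives uniqueness, once the Taylor series is known
to be unique. Suppose two formal solutions agree up to $Y_{j+1}$ and
$\nabla p_{j-1}$. The differences $v,\pi$ of $Y_{j+2},p_j$ satisfy
$v+A_0\nabla\pi=0$ and $A_0^\top v\in\cV$, where $A_0=\cof F(0)$. Thus
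$\|v\|^2=0$.

Under the continuation hypothesis $e_5$ is bounded, because
$\nabla p=F^\top(f-\Box Y)$. Then \eqref{en} bounds every $e_n$. The solution
is therefore smooth up to $T$, and can be restarted there.

\emph{Step 4: weights.} Let $A=\cof F$. Applying $\Box$ to the constraint gives
\begin{equation}\label{peq}
\dv(A^\top A\nabla p)=\dv(A^\top f)+\{\partial_tY,\partial_tY\}
-\textstyle\sum_i\{\partial_iY,\partial_iY\}.
\end{equation}
Let $W$ stand for any field $\zeta y_i\partial_j$, and put
$W_R=(1-\zeta(y/R))W$. Assume inductively that $W^{\le k}\partial^a(Y,\nabla p)$
is bounded in $L^2$ on $[0,T]$ for all $a$. With $\Lambda=W_RW^k\partial^a$, let
$x_n$ and $z_n$ be the sums of $\|\partial^{\le1}\Lambda Y\|$ and of
$\|\nabla\Lambda p\|$ over all such $\Lambda$ with $|a|\le n$.

Commute $\Lambda$ through \eqref{peq} by \eqref{Lie}, and write each bracket as
$\dv B$ with the factor carrying more weighted fields first. Terms in which no
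factor carries all $k+1$ weighted fields are bounded uniformly in $R$, by the
induction hypothesis. Testing with $\Lambda p\in C_c^\infty(D)$ gives
$z_n\lesssim1+x_n+z_{n-1}$, where $z_{-1}=0$. The equation
$\Box Y=f-A\nabla p$ then gives $\|\Box\Lambda Y\|\lesssim1+x_n$. By the energy
inequality, $x_n$ and $z_n$ are bounded on $[0,T]$ uniformly in $R$. Letting
$R\to\infty$ completes the induction.
\end{proof}

\section{Estimate of the linearized system}\label{slin}
Let $G(t,y)$ be a smooth symmetric matrix with $G=I$ for $r\ge4$ and
$|\partial^{\le1}(G-I)|\le\delta$, where $\delta$ is small depending on $K$. In
this section $u\in C^2([0,T];H^2)$ and $\nabla q\in C([0,T];L^2)$ solve
\begin{equation}\label{L}
G\Box u+\nabla q=g,\qquad\dv u=0,\qquad u|_{\partial D}=0 .
\end{equation}
Our aim is to bound $\|u\|_{\cX}$ by
\[
d=\|u(0)\|_{H^1}+\|\partial_tu(0)\|_{L^2\cap L^{4/3}}+\|g\|_{\cN}.
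\]
Fix a splitting $g=g_1+g_2$ with
$\|g_1\|_{L^1(L^2\cap L^{4/3})}+\|g_2\|_{L^2L^{2,2-s}}\le2d$.

We first estimate the pressure by the shear on the boundary.

\begin{lem}\label{pres}
Let $\mu(t)=\|\partial_\nu u\|_{L^2(\partial D)}+\|g_2\|_{L^{2,2-s}}$. Then
$q=q_1+q_2$, where at each time
\[
\|\nabla q_1\|\lesssim\|g_1\|,\qquad \|1_{r\ge1}\nabla q_2\|_{L^{2,s}}\lesssim\mu,
\]
and, for all $\Psi\in L^2(D)\cap H^1(D_1)$,
\begin{equation}\label{half}
\Big|\int\nabla q_2\cdot\Psi\Big|\lesssim
\mu\,\|\Psi\|^{1/2}\big(\|\Psi\|+\|\nabla\Psi\|_{L^2(D_1)}\big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Define $q_1$ by requiring $\int G^{-1}(\nabla q_1-g_1)\cdot\nabla\varphi=0$ for
all $\nabla\varphi\in L^2$. This gives the first bound. We have
$\partial_t^2u\in\cV$ and $\Delta u=\nabla^\perp\curl u$. So if
$\nabla\varphi\in L^2$ is of class $H^1$ near $\partial D$, then
\[
\int G^{-1}\nabla q_2\cdot\nabla\varphi=\int G^{-1}g_2\cdot\nabla\varphi
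+\int_{\partial D}\curl u\;\partial_\tau\varphi,
\]
where $\tau$ is a suitably oriented unit tangent. On $\partial D$ we have
$|\curl u|\le|\partial_\nu u|$.

Choose $\varphi$ so that $G^{-1}\nabla\varphi-\Psi\in\cV$. The left side becomes
$\int\nabla q_2\cdot\Psi$, and $\|\nabla\varphi\|\lesssim\|\Psi\|$. Boundary
regularity for this Neumann problem gives
\[
\|\nabla\varphi\|_{H^1(D_{3/4})}\lesssim\|\Psi\|+\|\nabla\Psi\|_{L^2(D_1)}.
\]
Now \eqref{half} follows from the trace inequality
$\|h\|_{L^2(\partial D)}^2\lesssim\|h\|\,\|h\|_{H^1(D_{3/4})}$.

The choice $\Psi=1_{r\ge1}\nabla q_2$ yields $\|1_{r\ge1}\nabla q_2\|\lesssim\mu$.
Extend $g_2$ by zero. Then $\|\cR g_2\|_{L^{2,s}}\lesssim\mu$. For $r>4$, the
field $\nabla q_2-\cR g_2$ is the gradient of a harmonic function and has $L^2$
norm $\lesssim\mu$. By its Laurent expansion it is $O(\mu r^{-2})$ for $r\ge5$.
Since $s<1$, the weighted bound follows.
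\end{proof}

Next we prove the desired estimate up to a term of lower order.

\begin{lem}\label{high}
With $J=\|u\|_{L^2L^{2,s-2}}$, there holds
\[
\|u\|_{\cX}+\|1_{r\ge1}\Box u\|_{\cP_0}\lesssim d+J .
\]
\end{lem}

\begin{proof}
\emph{Step 1: energy and local energy.} The gradient of a field $h(r)\omega$ is
symmetric, with eigenvalues $h'$ and $h/r$. In the region where $m_0=y$, change
$m_0$ smoothly into $h(r)\omega$ with $h$ nondecreasing and eventually
constant. Then add a small multiple of $(2-\jr^{1-2s})y/\jr$. We obtain a field
$m$ and a constant $c>0$ with
\[
m\cdot\nu\ge c,\qquad \xi\cdot(\nabla m)\xi\ge2c\jr^{-2s}|\xi|^2,\qquad
|\nabla^jm|\lesssim\jr^{-j}\quad(j\ge0).
\]
Put $k=\frac12\dv m-c\jr^{-2s}$ and $\mathcal Mu=m\cdot\nabla u+ku$. Set
\begin{gather*}
E=\|\partial u\|_{L^\infty L^2},\qquad H=\|u\|_{L^\infty L^{2,-1}},\\
L=\|\partial u\|_{L^2L^{2,-s}}+\|\partial_\nu u\|_{L^2L^2(\partial D)} .
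\end{gather*}
Testing \eqref{L} with $\partial_tu$, and differentiating $\|\jr^{-1}u\|^2$ in
time, we get
\begin{equation}\label{EH}
E^2\lesssim d^2+d(E+L)+\delta L^2,\qquad H^2\lesssim d^2+JL .
\end{equation}

Integration by parts gives, with summation over $i,j$,
\begin{align*}
\int\Box u\cdot\mathcal Mu={}&\frac d{dt}\int\partial_tu\cdot\mathcal Mu
+\frac12\int_{\partial D}(m\cdot\nu)|\partial_\nu u|^2\\
&+\int\Big(\partial_im^j\,\partial_iu\cdot\partial_ju
+c\jr^{-2s}(|\partial_tu|^2-|\nabla u|^2)-\frac12\Delta k\,|u|^2\Big).
\end{align*}
The last integrand is at least $c\jr^{-2s}|\partial u|^2-C\jr^{-3}|u|^2$, and
$3\ge4-2s$. The same identity holds for $G\Box u$, with inner products taken
with respect to $G$, up to an error $O(\delta)\int_{D_4}|\partial^{\le1}u|^2$.

For the pressure term write $\mathcal Mu=\cL_{m\cdot\nabla}u+\Theta u$, where
$\Theta$ is a matrix with $|\nabla^{\le1}\Theta|\lesssim\jr^{-1}$. By
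\eqref{Lie}, $\cL_{m\cdot\nabla}u$ is divergence free. Its normal trace is
\[
(m\cdot\nu)\,\partial_\nu u\cdot\nu=(m\cdot\nu)\dv u=0 .
\]
Hence it is orthogonal to $\nabla q$. Split
$\Theta u=(1-\zeta)\Theta u+\zeta\Theta u$ and use Lemma \ref{pres}, noting
that $\|\mu\|_{L^2_t}\lesssim L+d$. This gives
\[
\int_0^T\Big|\int\nabla q\cdot\mathcal Mu\Big|\,dt
\lesssim dH+(L+d)J^{1/2}(J+L)^{1/2}.
\]
Altogether,
\[
L^2\lesssim E^2+H^2+J^2+\delta L^2+d(E+H+L+J)+(L+d)J^{1/2}(J+L)^{1/2}.
\]
By \eqref{EH} and Young's inequality, $E+H+L\lesssim d+J$ for small $\delta$.
Lemma \ref{pres} and \eqref{L} now give
\begin{equation}\label{boxu}
\|1_{r\ge1}\nabla q\|_{\cP_0}+\|1_{r\ge1}\Box u\|_{\cP_0}\lesssim d+J .
\end{equation}

\emph{Step 2: the ghost weight.} Regard $v=\zeta u$ as a function on $\R^2$. By
Step 1, $\|\Box v\|_{\cP_0}\lesssim d+J$. Alinhac's multiplier
$e^{-\arctan(t-r)}\partial_tv$ gives
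\[
\|\jc^{-1}\gd v\|_{L^2L^2}^2\lesssim\|\partial v(0)\|^2
+\int_0^T\!\!\int|\Box v||\partial_tv|\lesssim(d+J)^2 .
\]
On $D_2$ we use the bound for $L$. So $\jc^{-1}\gd u$ is controlled in $L^2L^2$
and in $L^\infty L^2$, and hence in $L^{5/2}L^2$.

\emph{Step 3: the $L^4$ norm.} Normalize $q$ to have mean zero on
$\{1<r<2\}$. Then $\Box v+\nabla(\zeta q)=h$, where
\[
h=\zeta g-\zeta(G-I)\Box u+[\Box,\zeta]u+q\nabla\zeta .
\]
By \eqref{boxu} and Poincar\'e's inequality, $\|h\|_{\cN}\lesssim d+J$. We
estimate the solution of $\Box\mathbb Pv=\mathbb Ph$ in
$\dot H^{1/2}\subset L^4$. The data and the $L^1L^{4/3}$ part of $h$ are
handled by the embedding $L^{4/3}\subset\dot H^{-1/2}$. Let $h_2$ be the other
part, restricted to $[0,t]$, and let $\tilde h_2(\tau,y)$ be its Fourier
transform in time. By Duhamel's formula, its contribution to
$\|\mathbb Pv(t)\|^2_{\dot H^{1/2}}$ is at most a constant times
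\[
\sum_\pm\int_{\R^2}\|\tilde h_2(\pm|\xi|,\cdot)\|_{L^1}^2\frac{d\xi}{|\xi|}
\lesssim\int_\R\|\tilde h_2(\tau,\cdot)\|_{L^{2,2-s}}^2\,d\tau\lesssim(d+J)^2 .
\]
Here we used $2-s>1$. Finally, $\cR v=\nabla\Delta^{-1}(u\cdot\nabla\zeta)$ has
$L^4$ norm $\lesssim\|u\cdot\nabla\zeta\|_{L^{4/3}}\lesssim H$, and
$\|u\|_{L^4(D_2)}\lesssim E+H$.
\end{proof}

To remove $J$ we need the resolvent at bounded frequencies. We use the
compactness argument familiar from the limiting absorption principle
\cite{Agmon}. The points that need care are the pressure and the logarithmic
singularity of the free resolvent at zero.

\begin{lem}\label{res}
For $\operatorname{Im}\lambda>0$ and $|\lambda|\le\Lambda$, there holds
\[
\|(\mathcal A-\lambda^2)^{-1}\mathbb P_Dg\|_{L^{2,s-2}}
\le C_\Lambda\|g\|_{L^{2,2-s}} .
\]
\end{lem}

\begin{proof}
Let $\Phi_\lambda=\frac i4H_0^{(1)}(\lambda r)$ and $\Phi_0=-\frac1{2\pi}\log r$.
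On $\R^2$, the kernel of $(-\Delta-\lambda^2)^{-1}\mathbb P$ is
\[
\mathsf K_\lambda=\Phi_\lambda I+\lambda^{-2}\nabla^2(\Phi_\lambda-\Phi_0).
\]
It is uniformly bounded for $|\lambda|r\ge1$. For $|\lambda|r\le1$, the series
of the Hankel function gives, with a constant $c_0$,
\[
\mathsf K_\lambda=\frac1{4\pi}\big(-\log(\lambda r)I+\omega\otimes\omega\big)
+c_0I+O(|\lambda|r).
\]
So for $y\ne0$, $\mathsf K'_\lambda=\mathsf K_\lambda+\frac1{4\pi}(\log\lambda)I$
extends continuously in $\lambda$ to the closed half disc, with
$|\mathsf K'_\lambda|\lesssim_\Lambda1+|\log r|$. Since $2-s>1$, convolution
with $\mathsf K'_\lambda$ is a Hilbert--Schmidt operator from $L^{2,2-s}$ to
$L^{2,s-2}$. It is continuous in $\lambda$ by dominated convergence.

Suppose the lemma is false. Then there are $\lambda_n\to\lambda$ and
$w_n\in\cV\cap H^1_0\cap H^2$ with
\[
(-\Delta-\lambda_n^2)w_n+\nabla q_n=g_n,\qquad
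\|w_n\|_{L^{2,s-2}}=1,\qquad\|g_n\|_{L^{2,2-s}}\to0 .
\]
By the spectral theorem, $\lambda$ is real. Normalize $q_n$ to have mean zero
on $D_2$. By Lemma \ref{std}(iii), $(w_n,q_n)$ is bounded in $H^2\times H^1$ on
every $D_R$. A subsequence converges in $H^1\times L^2$ on every $D_R$ to a
solution $(w,q)$ of the homogeneous Dirichlet problem.

Write $w_n=\nabla^\perp\psi_n$ with $\psi_n|_{\partial D}=0$, and put
$\tilde w_n=\nabla^\perp(\zeta\psi_n)$. On $\R^2$,
\[
(-\Delta-\lambda_n^2)\tilde w_n+\nabla(\zeta q_n)=h_n ,
\]
where $h_n-\zeta g_n$ is supported in $\{1\le r\le2\}$ and is linear in
$\nabla^{\le2}\psi_n$ and $q_n$. Hence $h_n\to h$ in $L^{2,2-s}$, with $h$
supported in that annulus. Moreover,
\[
\tilde w_n=\mathsf K'_{\lambda_n}*h_n-\frac{\log\lambda_n}{4\pi}\int h_n,
\qquad\nabla(\zeta q_n)=\cR h_n .
\]
The convolution converges in $L^{2,s-2}$. So the constant term is bounded, and
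we may assume that it converges. Thus $w_n\to w$ in $L^{2,s-2}$, and $w\ne0$.
For $r>2$ we have $q=\Delta^{-1}\dv h$ up to a constant, which we drop.

If $\lambda=0$, the boundedness of the constant term forces $\int h=0$. Then
$w=O(1)$ and $|\nabla w|+|q|=O(r^{-2})$ at infinity. Testing the equation with
$\overline w$ gives $\nabla w=0$. Hence $w=0$, a contradiction.

If $\lambda\ne0$, then for $r>2$
\[
w=w_*-\lambda^{-2}\nabla^2\Phi_0*h,\qquad
w_*=(I+\lambda^{-2}\nabla^2)\Phi_\lambda*h .
\]
The second term of $w$ is a gradient, and it and its derivatives are
$O(r^{-2})$. The field $w_*$ solves the Helmholtz equation, with
$w_*=O(r^{-1/2})$ and $\partial_rw_*=i\lambda w_*+O(r^{-3/2})$. Also
$q=O(r^{-1})$. Green's formula gives
\[
0=\operatorname{Im}\int_{r=R}(\partial_rw-q\omega)\cdot\overline w
=\lambda\int_{r=R}|w_*|^2+O(R^{-1/2}).
\]
By Rellich's lemma, $w_*=0$. So $\curl w$ vanishes for large $r$. It solves the
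Helmholtz equation in the connected set $D$, and hence vanishes identically.
Then $w$ is harmonic, and zero on $\partial D$ and at infinity. Again $w=0$, a
contradiction.
\end{proof}

We can now state the main linear estimate.

\begin{lem}\label{lin}
If $\delta$ is small enough, solutions of \eqref{L} satisfy
\[
\|u\|_{\cX}+\|1_{r\ge1}\Box u\|_{\cP_0}\lesssim
\|u(0)\|_{H^1}+\|\partial_tu(0)\|_{L^2\cap L^{4/3}}+\|g\|_{\cN}.
\]
\end{lem}

\begin{proof}
Let $h\in C_c^\infty((0,\infty)\times D)$ have norm one in $L^2L^{2,2-s}$, and
let $w$ solve $\partial_t^2w+\mathcal Aw=\mathbb P_Dh$ with zero data. Then $w$
is smooth in time with values in $H^2$ and grows at most polynomially. Lemma
\ref{high} with $G=I$ gives, for every $T'$,
\[
\int_0^{T'}\|\partial_tw\|^2_{L^{2,-s}}\,dt\lesssim
1+\int_0^{T'}\|w\|^2_{L^{2,s-2}}\,dt .
\]
Integrate against $2\eta e^{-2\eta T'}dT'$, where $\eta>0$. With norms on
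$(0,\infty)$ we get
\[
\|e^{-\eta t}\partial_tw\|_{L^2L^{2,-s}}\lesssim1+J_\eta,\qquad
J_\eta=\|e^{-\eta t}w\|_{L^2L^{2,s-2}}<\infty .
\]
Take the Fourier--Laplace transform on the line $\operatorname{Im}\lambda=\eta$.
Use Lemma \ref{res} for $|\lambda|\le\Lambda$, and
$|\hat w|\le\Lambda^{-1}|\widehat{\partial_tw}|$ elsewhere. By Plancherel's
theorem,
\[
J_\eta\le C_\Lambda+C\Lambda^{-1}(1+J_\eta).
\]
Fix $\Lambda$ large and let $\eta\to0$. Lemma \ref{high} then gives
$\|w\|_{\cX}\lesssim1$.

Now let $h$ be supported in $(0,T)\times D$, and let $w$ instead vanish near
$t=T$. By time reversal, the first four norms in the definition of $\cX$ are
$\lesssim1$ for $w$. Since $u$ and $w$ take values in $\cV\cap H^1_0$,
\[
\int_0^T\!\!\int u\cdot h=\int_0^T\!\!\int\big(g-(G-I)\Box u\big)\cdot w
+\int(\partial_tu\cdot w-u\cdot\partial_tw)\Big|_{t=0}.
\]
The terms with $g$ and with the data are $O(d)$. In the term with $G-I$ we
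integrate by parts once, which bounds it by $C\delta\|u\|_{\cX}$. Taking the
supremum over $h$ gives $J\lesssim d+\delta\|u\|_{\cX}$. Insert this in Lemma
\ref{high} and absorb the last term.
\end{proof}

\section{Weighted estimates and the null form}\label{sdec}
From now on, $Y$ is the solution of Lemma \ref{local} on $[0,T]$, with data as
in Theorem \ref{main}. Define
\begin{align*}
M={}&\sum_{|\alpha|\le N}\Big(\|\Gamma^\alpha Y\|_{\cX}
+\|1_{r\ge2}\Box\Gamma^\alpha Y\|_{\cP}
+\|\partial^{\le N+1-|\alpha|}\Gamma^\alpha Y\|_{\cH_4}\Big)\\
&+\sum_{|\alpha|\le N-1}\|1_{r\ge2}\Box\Gamma^\alpha Y\|_{\cP_0},
\end{align*}
and assume $M\ll1$. For $r\ge2$ the fields $\Gamma$ are the usual ones and
include $\nabla$. So $\cH_4$ may be replaced by any $\cH_R$, and
$\mathcal E_N^{1/2}\lesssim M$.

Call $|a|+|\alpha|$ the order of $\partial^a\Gamma^\alpha Y$, where always
$|\alpha|\le N$. By Sobolev's inequality, a term of order at most $N-1$ is
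$O(M)$ on $[0,T]\times D_R$. Hence
\begin{equation}\label{loc}
\|h_1h_2\|_{\cH_R}\lesssim_RM^2\quad\text{if $h_1$ has order $\le N+1$ and
$h_2$ has order $\le N-1$.}
\end{equation}
Together with Lemma \ref{std}(ii), the same pointwise bound gives
\begin{equation}\label{dec}
|\partial\Gamma^\gamma Y|\lesssim M\jr^{-1/2},\qquad|\gamma|\le N-2 .
\end{equation}
H\"older's inequality gives
$\|h\|_{L^{2,-1/2}}\le\|h\|_{L^{2,-s}}^{4/5}\|h\|^{1/5}$, and therefore
\begin{equation}\label{int}
\|\partial U\|_{L^{5/2}L^{2,-1/2}}\lesssim\|U\|_{\cX}.
\end{equation}

The first lemma treats products that contain a D'Alembertian.

\begin{lem}\label{prod}
Let $V=\Gamma^\gamma Y$ with $|\gamma|\le N-3$. Then there hold
\begin{align}
\big\||\partial V|\,h\big\|_{L^1(L^2\cap L^{4/3})}&\lesssim M\|h\|_{\cP},\label{p1}\\
\big\|1_{r\ge2}|\Box V||\partial U|\big\|_{L^1(L^2\cap L^{4/3})}
&\lesssim M\|U\|_{\cX}.\label{p2}
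\end{align}
\end{lem}

\begin{proof}
Let $\mathcal B=L^4\cap L^\infty$. By Sobolev's inequality,
\[
\|\partial V\|_{L^\infty\mathcal B}+\|\jr^{-s}\partial V\|_{L^2\mathcal B}\lesssim M .
\]
Apply $\|v\|_{L^4}^2\le\|\jr^{1/2}v\|_{L^\infty}\|v\|_{L^{2,-1/2}}$ to
$v=\nabla^{\le1}\partial V$. By \eqref{dec}, \eqref{int} and
$W^{1,4}\subset L^\infty$, we get $\|\partial V\|_{L^5\mathcal B}\lesssim M$.
These three bounds pair with the parts of $h$ in $L^1L^2$, $L^2L^{2,s}$ and
$L^{5/4}L^2$ respectively. This proves \eqref{p1}.

For $|y|\ge2$, $|\Box V(y)|$ is bounded by the $L^2$ norm of
$1_{r\ge2}\nabla^{\le2}\Box V$ on the unit disc about $y$. The latter function
has $\cP_0$ norm $\lesssim M$, since $|\gamma|+2\le N-1$. It follows that
$1_{r\ge2}|\Box V|\le h_1+h_2$, with
\[
\|h_1\|_{L^1(L^2\cap L^\infty)}+\|\jr^sh_2\|_{L^2(L^2\cap L^\infty)}\lesssim M .
\]
Pair $h_1$ with $\partial U\in L^\infty L^2$ and $h_2$ with
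$\partial U\in L^2L^{2,-s}$ to obtain \eqref{p2}.
\end{proof}

Next we adapt the weighted estimate of Klainerman and Sideris \cite{KS}. Our
weight
\[
\varpi=\min\{\jr,\jc,\jt\}
\]
is bounded near the obstacle, so no decay in time is required there.

\begin{lem}\label{KSl}
For $|\gamma|\le N-4$, there holds
$\jr^{1/2}\varpi\,|\partial\nabla\Gamma^\gamma Y|\lesssim M$.
\end{lem}

\begin{proof}
Let $V=\Gamma^\gamma Y$, at first with $|\gamma|\le N-2$, and let $h=\Box V$.
For $r\ge4$ and $t\ge1$,
\[
|h(t,y)|\lesssim\int_{1/2}^1|S^{\le1}h|(\rho t,\rho y)\,d\rho .
\]
For $r\ge2$ we have $Sh=\Box SV-2h$, so
$\|1_{r\ge2}S^{\le1}h\|_{\cP_0}\lesssim M$. Since
$\min(r,t)\le r^st^{1-s}$,
\[
\|\min(r,t)h(t)\|_{L^2(r\ge4)}\lesssim\frac1t\int_{t/2}^t
\|\min(r,t)S^{\le1}h(\tau)\|_{L^2(r\ge2)}\,d\tau\lesssim M(1+t^{\frac12-s}).
\]
The weight is bounded if $r\le4$ or $t\le1$. Therefore
\begin{equation}\label{wb}
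\|\min(\jr,\jt)\Box V\|\lesssim M .
\end{equation}

For $r\ge2$ we have
\[
\partial_t(S-1)V=t\partial_t^2V+r\partial_r\partial_tV,\qquad
\partial_r(S-1)V=t\partial_r\partial_tV+r\partial_r^2V .
\]
Substitute $\partial_t^2=\Delta+\Box$ and
$\partial_r^2V=\Delta V+O(r^{-1}|\partial\Gamma^{\le1}V|)$, and solve for
$\Delta V$ and $\partial_r\partial_tV$. As in \cite{KS}, this gives
\[
\jc\big(|\Delta V|+|\partial_r\partial_tV|\big)
\lesssim|\partial\Gamma^{\le1}V|+t|\Box V| .
\]
We have $\varpi t\lesssim\jc\min(\jr,\jt)$ and
$\varpi r^{-1}|\partial_\theta\partial_tV|\lesssim|\partial\Gamma V|$. With
\eqref{wb} we obtain $\|\varpi\Delta V\|+\|\varpi\nabla\partial_tV\|\lesssim M$.

The function $\zeta\varpi$ is uniformly Lipschitz and vanishes near $\partial D$.
Two integrations by parts give
$\|\zeta\varpi\nabla^2V\|\lesssim\|\zeta\varpi\Delta V\|+\|\nabla V\|$. Hence
$\|\varpi\,\partial\nabla\Gamma^\gamma Y\|\lesssim M$ for $|\gamma|\le N-2$.
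Lemma \ref{std}(ii) now proves the claim for $r\ge2$. On $D_2$ it is the local
pointwise bound.
\end{proof}

We turn to the null form
$Q(U,h)=\partial_tU\,\partial_th-\nabla U\cdot\nabla h$, applied to all pairs
of components. The ghost weight is needed only at the highest order.

\begin{lem}\label{null}
Let $U=(1-\chi)\Gamma^\beta Y$ and $V=\Gamma^\gamma Y$, with $|\beta|\le N$ and
$|\gamma|\le N-4$. Then $\|Q(U,\nabla V)\|_{\cP}\lesssim M^2$. If
$|\beta|\le N-1$, the same bound holds in $\cP_0$.
\end{lem}

\begin{proof}
Put $h=\nabla V$. Note that $\|U\|_{\cX}\lesssim M$ and that $U$ is supported
in $\{r\ge3\}$.

For $r\le\jt/2$, Lemma \ref{KSl} gives $|\partial h|\lesssim Mr^{-3/2}$. Since
$2s\le3/2$, we get $r^s|Q|\lesssim Mr^{-s}|\partial U|$. This part lies in
$L^2L^{2,s}$. For $r\ge2\jt$ we have $|\partial h|\lesssim M\jt^{-3/2}$, and
this part lies in $L^1L^2$.

In the remaining region $r\sim\jt$ and $\varpi\sim\jc$. We use
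\[
Q(U,h)=(\omega\cdot\gd U)\,\partial_th-\nabla U\cdot\gd h .
\]
The identity $r(\partial_t+\partial_r)=S+(r-t)\partial_t$ shows that
\begin{equation}\label{good}
r|\gd v|\lesssim|\Gamma v|+\jc|\partial v| .
\end{equation}
By \eqref{dec} and Lemma \ref{KSl}, $|\gd h|\lesssim M\jt^{-3/2}$. So the
second term of $Q$ lies in $L^1L^2$. The first term is bounded by
\[
CM\jt^{-1/2}\jc^{-1}|\gd U| .
\]
It lies in $L^{5/4}L^2$, because $\jt^{-1/2}\in L^{5/2}$.

If $|\beta|\le N-1$, apply \eqref{good} to $U$ as well. In our region
$\jc^{-1}$ has $L^4$ norm $\lesssim\jt^{1/4}$, and
$\|\Gamma U\|_{L^4}\lesssim M$. So the first term has $L^2$ norm
$\lesssim M^2\jt^{-5/4}$, and it lies in $L^1L^2$.
\end{proof}

\section{Energy estimate}\label{sen}
In this section we prove that $M\lesssim\epsilon+M^2$. Let $\ell(\alpha)$ be
the number of letters of $\alpha$ other than $\partial_t$. Write
$\beta\prec\alpha$ if $\beta$ arises from $\alpha$ by deleting one or more such
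letters. Put
\[
M_\ell=\sum_{|\alpha|\le N,\ \ell(\alpha)\le\ell}\|\Gamma^\alpha Y\|_{\cX},
\qquad M_{-1}=0 .
\]

\subsection{The commuted system and regularity near the obstacle}
We write the momentum equation as
\begin{equation}\label{E2}
\Box Y+\nabla p=\mathsf n,\qquad \mathsf n=F^\top f-(\nabla Y)^\top\Box Y .
\end{equation}
Set $\hat\cL_S=\cL_S+2$ and $\hat S=S+2$. For the other letters set
$\hat\cL_\Gamma=\cL_\Gamma$ and $\hat\Gamma=\Gamma$. Define
$Y^\alpha=\cL^\alpha Y$ and $p^\alpha=\hat\Gamma^\alpha p$. Both $\cL^\alpha$
and $\hat\cL^\alpha$ have the form
\begin{equation}\label{tri}
\Gamma^\alpha+\sum_{\beta\prec\alpha}c_\beta(y)\Gamma^\beta,
\end{equation}
with smooth matrices $c_\beta$ that are constant for $r\ge2$. Multiplication by
such matrices is bounded on $\cX$.

The operators $\Box\cL_\Gamma-\hat\cL_\Gamma\Box$ and
$\nabla\hat\Gamma-\hat\cL_\Gamma\nabla$ vanish for $\Gamma=\partial_t$. For the
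other letters their coefficients are independent of $t$ and vanish for $r\ge2$.
The first has order at most two, and the second has the form $c(y)\nabla$.
Apply $\hat\cL^\alpha$ to \eqref{E2}, and substitute
$\nabla p=\mathsf n-\Box Y$ in the commutators. We obtain
\begin{equation}\label{Ea}
\Box Y^\alpha+\nabla p^\alpha=\Gamma^\alpha\mathsf n
+\sum_{\beta\prec\alpha}c'_\beta(y)\Gamma^\beta\mathsf n+\mathsf l^\alpha .
\end{equation}
The matrices $c'_\beta$ are of the same kind as $c_\beta$. The term
$\mathsf l^\alpha$ is a linear combination of $\partial^{\le2}\Gamma^\beta Y$,
$\beta\prec\alpha$, with smooth time-independent coefficients that vanish for
$r\ge2$.

The constraint commutes exactly. By \eqref{con}, \eqref{Lie} and the symmetry
of the bracket,
\begin{equation}\label{Ca}
\dv(Y^\alpha+b^\alpha)=0,\qquad
b^\alpha=\sum_{|\beta|\ge|\gamma|}c_{\beta\gamma}B(\Gamma^\beta Y,\Gamma^\gamma Y).
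\end{equation}
The sum runs over the splittings of $\alpha$ into two complementary subwords.
We have $c_{\beta\gamma}=1$ if $|\beta|>|\gamma|$, and $c_{\beta\gamma}=\frac12$
otherwise. Since $N\ge7$, every $\gamma$ in the sum has $|\gamma|\le N-4$ when
$|\alpha|\le N$.

The following lemma recovers the spatial derivatives near the obstacle without
increasing $\ell$.

\begin{lem}\label{reg}
For $|\alpha|\le N$, $|a|+|\alpha|\le N+1$ and $R\ge4$, there holds
\[
\|\partial^a\Gamma^\alpha Y\|_{\cH_R}\lesssim_RM_{\ell(\alpha)}+\epsilon+M^2 .
\]
\end{lem}

\begin{proof}
Time derivatives can be absorbed in the word without changing $\ell$. So the
claim follows from the definition of $\cX$ if $\partial^a$ contains at most one
spatial derivative. We argue by induction on the number $k+2$ of spatial
derivatives and, for fixed $k$, on $\ell(\alpha)$, for all $R$ at once.

Let $|\alpha|+k\le N-1$, and apply Lemma \ref{std}(iii) to $(Y^\alpha,p^\alpha)$,
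using \eqref{Ea} and \eqref{Ca}. The term $\nabla^{\le k}\partial_t^2Y^\alpha$
has fewer spatial derivatives. The terms $\nabla^{\le k}\mathsf l^\alpha$ and
$\nabla^{\le k+2}(Y^\alpha-\Gamma^\alpha Y)$ have smaller $\ell$. The terms
with $f$ contribute $O(\epsilon)$. The remaining terms of
$\nabla^{\le k}\Gamma^\beta\mathsf n$ and $\nabla^{\le k+1}\dv b^\alpha$ are
products of total order at most $N+2$, whose factors have order at most $N+1$.
They contribute $O(M^2)$ by \eqref{loc}.
\end{proof}

We now isolate the only term of \eqref{Ea} that loses a derivative.

\begin{lem}\label{red}
For $|\alpha|\le N$, there holds
\[
F^\top\Box Y^\alpha+\nabla p^\alpha=O_{\cN}(M_{\ell(\alpha)-1}+\epsilon+M^2).
\]
\end{lem}

\begin{proof}
Add $(\nabla Y)^\top\Box Y^\alpha$ to both sides of \eqref{Ea}. Lemma \ref{reg}
bounds $\mathsf l^\alpha$, and the terms with $f$ are $O_{\cN}(\epsilon)$.

For $r\ge2$, all other terms are bounded by products
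$|\nabla\Gamma^\gamma Y||\Box\Gamma^\beta Y|$ with $|\beta|+|\gamma|\le N$. One
of the two lengths is at most $N-3$, so Lemma \ref{prod} applies.

On $D_2$, the only term with a factor of order $N+2$ in \eqref{Ea} is
$-(\nabla Y)^\top\Box\Gamma^\alpha Y$. It cancels the leading part of the added
term. The rest is covered by \eqref{loc}.
\end{proof}

\subsection{The divergence-free unknown}
Fix $|\alpha|\le N$. On $\R^2$ define
\[
\nabla\phi=\cR\big((1-\chi)b^\alpha\big).
\]
The function $\phi$ is harmonic in $B_3$. So $\nabla\phi=\nabla^\perp\psi$
there, with $\psi$ harmonic and $\psi(t,0)=0$. Put
\begin{equation}\label{u}
e=\nabla^\perp\big((1-\zeta)\psi\big),\qquad
u=Y^\alpha+\chi b^\alpha+\nabla\phi-e .
\end{equation}
By \eqref{Ca}, $\dv u=0$. On $\partial D$ we have $Y^\alpha=b^\alpha=0$ and
$e=\nabla\phi$. Hence $u|_{\partial D}=0$.

The next lemma shows that $u$ carries the energy of $Y^\alpha$, up to a
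quadratic error.

\begin{lem}\label{equiv}
There hold $\|u-Y^\alpha\|_{\cX}+\|\Box\nabla\phi\|_{\cP}\lesssim M^2$ and
\begin{equation}\label{Bu}
\Box u=\big(I+\chi(F^{-1}-I)\big)\Box Y^\alpha+\Box\nabla\phi+O_{\cN}(M^2).
\end{equation}
If $|\alpha|\le N-1$, then also $\|\Box\nabla\phi\|_{\cP_0}\lesssim M^2$.
\end{lem}

\begin{proof}
\emph{The gradient correction.} In this part, norms are taken over $\R^2$. The
field $\nabla\phi$ is a linear combination of terms $\cR B(U,V)$, with $U,V$ as
in Lemma \ref{null}. Since the bracket is symmetric, we may interchange the
arguments of $B$ under $\cR$. Thus
\begin{align}
\partial\cR B(U,V)&=\cR\big(B(\partial U,V)+B(\partial V,U)\big),\label{d1}\\
\Box\cR B(U,V)&=\cR\big(B(\Box U,V)+B(\Box V,U)\big)\notag\\
&\quad+2\cR\Big(B(\partial_tU,\partial_tV)
-\sum_iB(\partial_iU,\partial_iV)\Big).\label{d2}
\end{align}

By \eqref{dec}, the argument of $\cR$ in \eqref{d1} is
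$O(M\jr^{-1/2}|\partial U|)$. By Lemma \ref{std}(i) and \eqref{int},
$\partial\nabla\phi$ has norm $\lesssim M^2$ in $L^\infty L^2$, in
$L^2L^{2,-s}$ and in $L^{5/2}L^2$. The last bound controls the ghost weight
norm. Similarly, $|B(U,V)|\lesssim M\jr^{-1/2}|U|$. So $\nabla\phi$ has norm
$\lesssim M^2$ in $L^\infty L^4$ and in $L^2L^{2,s-3/2}$, where we use
$|s-\frac32|<1$. Hence $\|\nabla\phi\|_{\cX}\lesssim M^2$.

We have $\|\Box U\|_{\cP}\lesssim M$. So the first two terms of \eqref{d2} have
$L^1L^2$ norm $\lesssim M^2$, by \eqref{p1} and \eqref{p2}. In the last term,
the argument of $\cR$ is a linear combination of components of $Q(U,\nabla V)$.
Since $\cR$ is bounded on $\cP$ and on $\cP_0$, Lemma \ref{null} gives both
bounds for $\Box\nabla\phi$.

\emph{The boundary correction.} The map $\nabla\phi|_{B_3}\mapsto e$ is linear
and independent of $t$. By interior estimates for harmonic functions, it is
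bounded from $L^2(B_3)$ to every $H^k$. Moreover, $e$ vanishes for $r\ge2$, and
$\partial_t^2\nabla\phi=\Box\nabla\phi$ in $B_3$. Hence
\[
\|\partial^{\le1}e\|\lesssim\|\partial_t^{\le1}\nabla\phi\|_{L^2(B_3)},\qquad
\|\Box e\|\lesssim\|\nabla\phi\|_{L^2(B_3)}+\|\Box\nabla\phi\|_{L^2(B_3)} .
\]
It follows that $\|e\|_{\cX}+\|\Box e\|_{\cN}\lesssim M^2$.

\emph{The local correction.} Since $|\gamma|+3\le N-1$, \eqref{loc} gives
$\|\chi b^\alpha\|_{\cX}\lesssim M^2$ and
\[
\Box(\chi b^\alpha)=\chi\sum c_{\beta\gamma}
B(\Box\Gamma^\beta Y,\Gamma^\gamma Y)+O_{\cN}(M^2).
\]
The terms with $|\beta|\le N-1$ are $O_{\cN}(M^2)$ as well. If $|\alpha|=N$,
there remains $\chi B(\Box\Gamma^\alpha Y,Y)$. By \eqref{con}, \eqref{tri} and
\eqref{loc}, we get
\[
\Box(\chi b^\alpha)=\chi(F^{-1}-I)\Box Y^\alpha+O_{\cN}(M^2).
\]
This also holds for $|\alpha|<N$, when both sides are $O_{\cN}(M^2)$. Adding
the three corrections proves the lemma.
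\end{proof}

\subsection{Highest-order energy estimate}
\begin{proof}[Proof of Theorem \ref{main}]
Let $G=I+\chi(F^\top F-I)$. Since $|\partial^{\le1}(G-I)|\lesssim M$, this
matrix satisfies the assumptions of Section \ref{slin}. Fix $|\alpha|\le N$,
let $u$ be given by \eqref{u}, and multiply \eqref{Bu} by $G$. The matrix
\[
G\big(I+\chi(F^{-1}-I)\big)-F^\top
\]
vanishes for $r\le3$, and is $O(|\nabla Y|)$ elsewhere. By \eqref{p1}, its
product with $\Box Y^\alpha$ is $O_{\cN}(M^2)$. The same is true of
$(G-I)\Box\nabla\phi$, by \eqref{p1} and Lemma \ref{equiv}. Lemma \ref{red}
therefore gives
\[
G\Box u+\nabla(p^\alpha-\Box\phi)=O_{\cN}(M_{\ell(\alpha)-1}+\epsilon+M^2).
\]

At $t=0$, \eqref{small} bounds $\partial^{\le1}\Gamma^\beta Y$ in
$L^2\cap L^{4/3}$ for $|\beta|\le N$. By \eqref{u}, \eqref{d1} and Lemma
\ref{std}(i), it follows that
$\|u(0)\|_{H^1}+\|\partial_tu(0)\|_{L^2\cap L^{4/3}}\lesssim\epsilon$. Lemma
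\ref{lin} now yields
\begin{equation}\label{fin}
\|u\|_{\cX}+\|1_{r\ge1}\Box u\|_{\cP_0}\lesssim M_{\ell(\alpha)-1}+\epsilon+M^2 .
\end{equation}
By Lemma \ref{equiv} and \eqref{tri}, $M_\ell\lesssim M_{\ell-1}+\epsilon+M^2$
for $0\le\ell\le N$. Since $M_{-1}=0$, we conclude that
\[
M_N\lesssim\epsilon+M^2 .
\]

Lemma \ref{reg} gives the same bound for the $\cH_4$ norms in $M$. For the
remaining norms, solve \eqref{Bu} for $\Box Y^\alpha$ and use \eqref{fin} and
Lemma \ref{equiv}. This bounds $1_{r\ge2}\Box Y^\alpha$ by $C(\epsilon+M^2)$ in
$\cP$, and in $\cP_0$ if $|\alpha|\le N-1$. For $r\ge2$ the triangular relation
\eqref{tri} has constant coefficients, so these bounds pass to
$\Box\Gamma^\alpha Y$. We have proved that, whenever $M$ is small enough,
\[
M\le C(\epsilon+M^2),
\]
with $C$ independent of $T$.

By Lemma \ref{local}, $M$ is finite and continuous in $T$. Its limit as $T\to0$
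is $O(\epsilon)$. For small $\epsilon_0$, a continuity argument gives
$M\lesssim\epsilon$ on the whole interval of existence. In particular,
$|\nabla Y|\le\delta_0$ and $\|\partial^{\le7}Y(t)\|\lesssim\epsilon\jt$. By
Lemma \ref{local}, the solution is global and unique. The energy bound follows
from $\mathcal E_N^{1/2}\lesssim M$.

It remains to prove scattering. The function $v=\zeta Y$ satisfies
$\Box v\in\cP_0$ on $[0,\infty)\times\R^2$. Since $s>\frac12$, Plancherel's
theorem in $t$ and the trace theorem on circles give the standard estimate
\[
\|e^{\pm it|\nabla|}h\|_{L^2(\R;L^{2,-s})}\lesssim\|h\| .
\]
By its dual and Minkowski's inequality, the integrals
$\int_0^\infty e^{\pm it|\nabla|}\Box v\,dt$ converge in $L^2$. Hence
$\|\partial(v-Y^+)\|\to0$ for a free wave $Y^+$ of finite energy. Also
$\|\partial^{\le1}Y\|_{L^2(D_2)}\to0$, because
$\partial^{\le2}Y\in L^2L^2(D_2)$. So we may replace $v$ by $Y$ on $D$.

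Finally, $\dv v=Y\cdot\nabla\zeta-\zeta\det\nabla Y$ lies in $L^{5/2}L^2$, by
\eqref{dec} and \eqref{int}. Thus $\|\dv Y^+\|\to0$ along a sequence of times.
By the Riemann--Lebesgue lemma, $\|\dv Y^+(t)\|^2$ tends to
$\frac12\|\partial\cR Y^+(0)\|^2$. Therefore $\dv Y^+=0$, and the proof is
complete.
\end{proof}

\end{document}
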